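\documentclass{amsart}
\usepackage[letterpaper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amsthm,amssymb,bm,hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sz}{\mathfrak{s}}
\newcommand{\cu}{\mathfrak{c}}
\newcommand{\an}{\mathsf{c}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Long-Lived Charges in Perturbations of the Toda Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We perturb the Toda Hamiltonian by a general smooth on-site term of strength $\eps$, and run the resulting deterministic dynamics from thermal equilibrium. We prove that each Toda charge stays constant, up to a vanishing fraction of its equilibrium fluctuations, until time $\eps^{-7/6+o(1)}$. This holds at every temperature and pressure, uniformly as the number of particles tends to infinity. For the Fermi--Pasta--Ulam--Tsingou chain at inverse temperature $\beta$, we reach time $\beta^{3/2-o(1)}$. The scales known before were $\eps^{-1}$ and $\beta$. Those predicted by kinetic theory, which we do not reach, are $\eps^{-2}$ and $\beta^2$. The main step combines master symmetries with an integration by parts, to show that Fermi's golden rule rates for the Toda lattice are bounded up to logarithms.
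\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preface}

Generalized hydrodynamics \cite{BCDF,CDY} describes an integrable many-body system through its infinitely many conservation laws, or equivalently through quasiparticles whose spectral parameters never change. For the Toda lattice at sufficiently small density, much of this theory has been proven. Aggarwal \cite{A1,A2} defined the quasiparticles at thermal equilibrium and determined their velocities. Aggarwal--Nicoletti then found their fluctuations \cite{AN1} and derived the Euler scale hydrodynamic limit \cite{AN2}.

These proofs rely on exact conservation of the spectrum of the Lax matrix. A physical chain is at best close to an integrable one, so the relevance of the theory depends on how long its conservation laws survive a perturbation of strength $\eps$. The prediction \cite{FGV,DBD}, supported by simulations \cite{FZZ}, is given by Fermi's golden rule. The effect of first order in $\eps$ should average out, and a collision term should appear only at times of order $\eps^{-2}$. Establishing this for the Toda lattice is raised as an open problem in \cite[Section 1.1]{AN2}. The oldest instance of the question is the Fermi--Pasta--Ulam--Tsingou (FPUT) chain. At low temperature it is a perturbation of the Toda lattice with $\eps$ of order $\beta^{-1}$, and its slow thermalization is attributed to this fact \cite{BCP}.

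The KAM and Nekhoroshev theories do not apply here, since they require $\eps$ to shrink as the number $N$ of particles grows. Estimates uniform in $N$ have instead been obtained by averaging over the Gibbs measure, following Carati \cite{Car}. In this way, Maiocchi--Bambusi--Carati \cite{MBC} showed that packets of FPUT normal modes keep their energies for times of order $\beta$. Grava--Maspero--Mazzuca--Ponno \cite{GMMP}, in the work closest to ours, showed that the Toda charges are preserved by the FPUT dynamics on the same time scale. Their mechanism is static. The time derivative of a charge has relative size $\eps$, and one integrates this bound using stationarity. To pass the time $\eps^{-1}$ one must exhibit cancellation in the time integral, for a non-integrable system in the thermodynamic limit. We are not aware of an earlier result doing so for perturbations of the Toda lattice.

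We prove such cancellation with a power saving. Theorem \ref{main} shows that the Toda charges are preserved until time $\eps^{-7/6+o(1)}$, with no restriction on the density and no added noise. The perturbation need not be translation invariant, so diatomic and disordered chains are included. On this time scale the continuity equations for the charges acquire no collision term, and heat transport stays ballistic (Corollary \ref{consequences}). For the FPUT chain at low temperature, Theorem \ref{fput} raises the exponent of \cite{MBC,GMMP} from $1$ to $3/2$. These are partial answers to the problem above: we do not reach the exponent $2$, and we do not treat initial data far from equilibrium.

The proof of Theorem \ref{main} does not use eigenvector localization. It is based on the master symmetries of the Toda lattice \cite{OFZR,Dam}, in the form in which they appear as Virasoro constraints \cite{AvM}. We extract decay in time from a commutator identity, an idea familiar from Mourre's theory \cite{Mou}. The proof of Theorem \ref{fput} expands around the harmonic chain in the equilibrium state, as Lukkarinen--Spohn \cite{LS2} did for the nonlinear Schr\"odinger equation. It uses the four-phonon resonances studied in \cite{LS1}, and it bounds iterated integrals by bisection, as in rough path theory \cite{Lyo}.

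\subsection{The Toda Lattice and Its Perturbations}

A configuration consists of a momentum and a stretch $z_x=(p_x,r_x)\in\mathbb{R}^2$ at each site $x\in\mathbb{Z}/N\mathbb{Z}$. A Hamiltonian $G$ generates the vector field $X_G$ given by
\[
X_G r_x=\partial_{p_{x+1}}G-\partial_{p_x}G,\qquad X_G p_x=\partial_{r_x}G-\partial_{r_{x-1}}G .
\]
We have $X_GG'=-X_{G'}G$, and $X_G$ preserves Lebesgue measure, $\sum_x p_x$, and $\sum_x r_x$.

Put $a_x=e^{-r_x/2}$. The \emph{Lax matrix} $L$ is the doubly infinite, $N$-periodic, symmetric tridiagonal matrix with $L_{xx}=p_x$ and $L_{x,x+1}=a_x$. For $j\ge1$, define the charge density, its current, and the \emph{charge} by
\[
q_j(x)=\frac{(L^{j+1})_{xx}}{j+1},\qquad J_j(x)=\frac{a_x(L^{j+1})_{x,x+1}}{j+1},\qquad H_j=\sum_{x=1}^N q_j(x).
\]
Then $H_1=\sum_x(p_x^2/2+e^{-r_x})$ is the Toda Hamiltonian. The vector fields $X_j=X_{H_j}$ are
\begin{equation}\label{xj}
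X_jr_x=(L^j)_{x+1,x+1}-(L^j)_{xx},\qquad X_jp_x=a_{x-1}(L^j)_{x-1,x}-a_x(L^j)_{x,x+1}.
\end{equation}
Their flows commute and conserve every charge \cite{Fla}, and $X_1q_j(x)=J_j(x-1)-J_j(x)$.

\begin{definition}
Set $\sz(p,r)=1+p^2+e^{-r}+|r|$. A family $A=(A_x)$ of smooth functions is \emph{tame} if there are constants $D,C_0,C_1,\ldots$ with the following property. Each $A_x$ depends only on the $z_y$ with $|y-x|\le D$, and its partial derivatives of order $k$ are bounded by $C_k\max_{|y-x|\le D}\sz(z_y)^{C_k}$.
\end{definition}

\begin{assumption}\label{assume}
Fix $\beta,\theta>0$. Let $W_x=W_x(p_x,r_x)$ be a tame family with $W_x\ge -C_0\sz(z_x)$, and put $\bm W=\sum_xW_x$. Let $\eps>0$ be sufficiently small and $N\ge\eps^{-1}$. Define $H^\eps=H_1+\eps\bm W$, and let $\mu^\eps$ be the product probability measure with density proportional to
\[
\exp\Big(-\beta H^\eps-\theta\sum_xr_x\Big).
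\]
We write $\E_\eps$, $\Var_\eps$, and $\|\cdot\|_\eps$ for its expectation, variance, and $L^2$ norm. For a function $G$, we write $G^\eps(t)$ for its evolution under the flow of $H^\eps$.
\end{assumption}

The function $\beta H^\eps+\theta\sum_xr_x$ is conserved and has compact sublevel sets. Hence the flow exists for all time and preserves $\mu^\eps$. The measure $\mu=\mu^0$ is the thermal equilibrium considered in \cite{A2}. Examples of admissible perturbations are $W_x=r_x^4$, and $W_x=\eta_xp_x^2$ for any bounded sequence $(\eta_x)$; the latter changes the masses.

\subsection{Results}

Our main result is proven in Section \ref{proofmain}.

\begin{thm}\label{main}
Under Assumption \ref{assume}, for every $j\ge1$ and $\delta>0$ there is a constant $C$, independent of $N$, $\eps$, and $t$, such that for all $t\ge0$,
\begin{equation}\label{mainbound}
\big\|H_j^\eps(t)-H_j\big\|_\eps\le CN^{1/2}\eps^{-\delta}\big(\eps t^{1/2}+\eps^{7/6}t\big).
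\end{equation}
\end{thm}

The static bound for the left side is $CN^{1/2}\eps t$. The first term in \eqref{mainbound} is the one predicted by the golden rule, and the conjecture amounts to removing the second.

To state the consequences, let $\widehat H_j$ be $H_j$ minus its orthogonal projection in $L^2(\mu^\eps)$ onto the span of the exactly conserved quantities $1$, $\sum_xp_x$, $\sum_xr_x$, and $H^\eps$.

\begin{cor}\label{consequences}
Under Assumption \ref{assume}, fix $j\ge2$ and $\delta\in(0,1/6)$. There are constants $c,C>0$ such that the following hold for $0\le t\le\eps^{-7/6+\delta}$.
\begin{enumerate}
\item The charges do not relax: $\E_\eps[\widehat H_j^\eps(t)\widehat H_j]\ge(1-C\eps^\delta)\|\widehat H_j\|_\eps^2$, and $\|\widehat H_j\|_\eps^2\ge cN$.
\item The Toda continuity equations hold for the fluctuation fields. If $f$ is a fixed smooth function on $\mathbb{R}/\mathbb{Z}$ and $f_x=f(x/N)$, then
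\[
\Var_\eps\bigg(\sum_xf_x\big(q_j^\eps(x;t)-q_j(x)\big)-\int_0^t\sum_x(f_{x+1}-f_x)J_j^\eps(x;s)\,ds\bigg)\le C_fN\eps^\delta .
\]
\item Heat transport is ballistic. Suppose that $W_x$ depends only on $r_x$, put $V_x(r)=e^{-r}+\eps W_x(r)$, and let $\mathcal J=-\sum_xp_{x+1}(V_x'(r_x)+\theta/\beta)$ be the total heat current. Then $\|\int_0^t\mathcal J^\eps(s)\,ds\|_\eps^2\ge cNt^2$.
\end{enumerate}
\end{cor}

By the third statement, the finite-time Green--Kubo conductivity reaches at least $\eps^{-7/6+o(1)}$.

Our second theorem, proven in Section \ref{fputsection}, concerns the FPUT chain. The condition on $b$ says that the origin is the unique global minimum of the potential.

\begin{thm}\label{fput}
Fix $b>1/3$ and let $V(r)=r^2/2-r^3/6+br^4/24$. Let $\Phi_t$ be the flow of $H=\sum_x(p_x^2/2+V(r_x))$, and let $\nu_\beta$ be the probability measure with density proportional to $e^{-\beta H}$. For every $j\ge1$ and $\delta>0$, there is a constant $C$ such that, for all $\beta\ge C$, $N\ge\beta$, and $t\ge0$,
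\[
\beta\,\big\|H_j\circ\Phi_t-H_j\big\|_{L^2(\nu_\beta)}\le CN^{1/2}\beta^{\delta}\big(\beta^{-1}t^{1/2}+\beta^{-3/2}t\big).
\]
\end{thm}

For $j\ge2$, the part of $\beta H_j$ orthogonal to $1$, $\sum_xp_x$, $\sum_xr_x$, and $H$ has norm at least $cN^{1/2}$ (Remark \ref{fputvariance}). So the chain cannot thermalize before time $\beta^{3/2-o(1)}$.

\subsection{Notation}

Constants may depend on $j$, $\delta$, and the constants of the tame families involved. Outside Section \ref{fputsection} they may also depend on $\beta$ and $\theta$, and we use the following conventions there. We set
\[
\ell=\log\eps^{-1},\qquad 1\le T\le\eps^{-1/3},\qquad R=\lceil T\ell^2\rceil ,
\]
where $T$ is a time scale, and all estimates are uniform in $T$. We write $u\lesssim v$ if $u\le\ell^Cv$.

The symbols $\E$, $\langle\cdot,\cdot\rangle$, and $\|\cdot\|$ refer to $L^2(\mu)$, and $G(s)$ is the evolution of $G$ under the Toda flow. A number is \emph{negligible} if it is $O(\eps^k)$ for every $k$. A random variable is negligible if each of its $L^q(\mu)$ norms, $q<\infty$, is. An event is \emph{overwhelmingly probable} if its complement has negligible probability. Intervals of sites are sets of consecutive integers.

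\section{Proof Outline}

\subsection{Master Symmetries}

Under the perturbed flow, the derivative of $H_j$ is $-\eps X_j\bm W$. So we need cancellation in the time integral of $X_j\bm W$, and we first look for it under the Toda flow.

The angle variables of the open Toda lattice move with velocities $-\lambda_k$, where the $\lambda_k$ are the Lax eigenvalues. Let $K=\sum_k\lambda_k^j\partial_{\lambda_k}$. Since $K$ changes these velocities,
\[
K\big(G(s)\big)=(KG)(s)+s\,(X_jG)(s).
\]
We multiply by a second observable and integrate $K$ by parts against $\mu$. This expresses $s$ times a time correlation of $X_jG$ through other correlations (Proposition \ref{ward}). The field $K$ is not local, but its nonlocal part is a combination of $X_1,\ldots,X_{j-1}$, which permits an induction on $j$. The outcome (Proposition \ref{golden}) is that the integral of $X_j\bm W$ over a time $T$ has variance $\lesssim T$ per site.

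\subsection{Correctors}

Let $\chi=\int_0^T(1-s/T)(X_j\bm W)(s)\,ds$. Per square root of the number of sites, $\chi$ has size $T^{1/2}$, and $X_1\chi+X_j\bm W$ has size $T^{-1/2}$. For the perturbed flow there is the further error $\eps X_{\bm W}\chi$, which involves derivatives of the Toda flow in its initial data.

A representation by non-intersecting paths shows that this flow is holomorphic on a polydisc of radius about $T^{-2}$. Displacements of that size barely change $\mu$. So $X_{\bm W}\chi$ is comparable to a difference quotient, of size $T^2\cdot T^{1/2}$. Balancing $T^{-1/2}$ against $\eps T^{5/2}$ gives $T=\eps^{-1/3}$, and hence the rate $\eps T^{-1/2}=\eps^{7/6}$.

\subsection{Heuristics for Longer Times}

The following comment is not rigorous and is not used below. In time $T$, the perturbation should change a spectral parameter by $\eps T^{1/2}$, and so displace its quasiparticle by $\eps T^{3/2}$. Comparison with a single Toda trajectory should therefore fail at $T=\eps^{-2/3}$. Even with optimal estimates, we would then expect our method to stop at time $\eps^{-4/3}$.

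\section{Miscellaneous Preliminaries}\label{prelim}

The lemmas of this section are proven in Appendix \ref{appendix}.

\subsection{The Open Toda Lattice}

The open lattice on $\Lambda=[1,n]$ has variables $p_1,\ldots,p_n$ and $r_1,\ldots,r_{n-1}$. Its flows are given by \eqref{xj} with $a_0=a_n=0$. We write $L_\Lambda$ for its Lax matrix, and $G^\Lambda(s)$ for the evolution of $G$ under its Toda flow.

Let $\lambda_1<\cdots<\lambda_n$ be the eigenvalues of $L_\Lambda$. Let $w_k>0$ be the squared first entries of its unit eigenvectors, considered up to a common factor. Then $(\lambda,w)$ are global coordinates \cite{Mos}. By the Jacobian formula of Dumitriu--Edelman \cite[Section 2]{DE},
\begin{equation}\label{jacobian}
\prod_{x=1}^ndp_x\prod_{x=1}^{n-1}dr_x=C_n\prod_{k=1}^nd\lambda_k\prod_{k=1}^{n-1}d\log(w_k/w_n).
\end{equation}
For $0\le x\le n$, define
\begin{gather*}
\tau_x=\sum_{\mathcal S\subseteq[1,n],\,|\mathcal S|=x}\ \prod_{k\in\mathcal S}w_k\prod_{k,l\in\mathcal S,\,k<l}(\lambda_k-\lambda_l)^2,\\
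h_i(x)=\sum_{y\le x}(L_\Lambda^i)_{yy},\qquad \cu_{ik}(x)=\sum_{y\le x<y'}(L_\Lambda^i)_{yy'}(L_\Lambda^k)_{y'y}.
\end{gather*}
Note that $\cu_{ik}(x)$ depends only on variables near $x$. The $\tau_x$ are Hankel determinants, and classical formulas for orthogonal polynomials \cite[Chapters 2 and 3]{Dei} give
\begin{equation}\label{rtau}
r_x=-\log\tau_{x+1}+2\log\tau_x-\log\tau_{x-1}.
\end{equation}

\begin{lem}\label{tau}
Sample $\mathcal S$ with probability proportional to its term in $\tau_x$. The power sums $P_i=\sum_{k\in\mathcal S}\lambda_k^i$ have means $h_i(x)$ and covariances $\cu_{ik}(x)$. Moreover $X_i=-\sum_k\lambda_k^iw_k\partial_{w_k}$, and
\begin{equation}\label{xtau}
X_i\log\tau_x=-h_i(x),\qquad X_kh_i(x)=-\cu_{ik}(x).
\end{equation}
\end{lem}

\begin{lem}\label{analytic}
Let $z$ be real initial data on $\Lambda=[1,n]$, and put $M=1+\|L_\Lambda\|$. For $0\le s\le2T$, the time $s$ map of the open Toda flow extends holomorphically to the polydisc of radius $c(nTM)^{-1}$ around $z$. On this polydisc each $r_x^\Lambda(s)$ stays within $C$, and each $p_x^\Lambda(s)$ within $CM^2$, of its value at $z$. Here $c$ and $C$ are absolute constants.
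\end{lem}

Along the open flow, $|p_x|$ and $a_x$ are at most $\|L_\Lambda\|$, and $r_x$ moves with speed at most $2\|L_\Lambda\|$. By Lemma \ref{analytic} and Cauchy's estimates, every derivative of $A_x^\Lambda(s)$ is therefore bounded by a polynomial in $n$, $T$, and $\max_{y\in\Lambda}\sz(z_y)$, whenever $A$ is tame. We call these the \emph{polynomial bounds}.

\subsection{Comparison Estimates}

The next two lemmas are standard light cone estimates; similar ones appear in \cite[Section 4]{A1}.

\begin{lem}\label{cone}
Consider two Toda trajectories, each open or periodic, whose domains contain an interval $\Lambda$. Suppose that on $\Lambda$ they agree at time $0$ and satisfy $|p_y|,a_y\le4\ell$ for $0\le s\le2T$. Call an endpoint of $\Lambda$ free if it is an endpoint of both domains. Then, for $0\le s\le 2T$, their variables $(p_y,r_y)$ differ by at most $e^{-\ell^2}$ at each $y\in\Lambda$ of distance at least $R$ from the non-free endpoints.
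\end{lem}

\begin{lem}\label{local}
Let $\Lambda$ be an interval of at most $\eps^{-1/2}$ sites.
\begin{enumerate}
\item With overwhelming probability, $\sz(z_y(s))\le\ell^2$ for all $y\in\Lambda$ and $0\le s\le2T$.
\item Let $A$ be tame, $0\le s\le2T$, and $\Lambda_x=[x-2R,x+2R]$. Then $A_x(s)-A_x^{\Lambda_x}(s)$ is negligible. If $x\in\Lambda$ and $A_x$ depends only on the variables of $\Lambda$, then $A_x^\Lambda(s)-A_x^{\Lambda\cap\Lambda_x}(s)$ is negligible.
\end{enumerate}
\end{lem}

We also need a general fact about stationary flows.

\begin{lem}\label{spectral}
For $i\in\{1,2\}$, suppose that $\|G_i\|^2\le g_i$, and that $\|\int_0^SG_i(s)\,ds\|^2\le g_iS$ for all powers of two $S\in[1,T]$. Then, for $0\le u\le2T$,
\[
\Big\|\int_0^uG_1(s)\,ds\Big\|^2\le Cg_1T,\qquad\Big|\int_0^u\langle G_1(s),G_2\rangle\,ds\Big|\le C(g_1g_2)^{1/2}\log(2T).
\]
\end{lem}

\section{Time Averages Under the Toda Dynamics}

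\subsection{The Golden Rule Bound}

This section proves the following estimate. It concerns only the unperturbed lattice, and $\eps$ serves only to set the scales.

\begin{prop}\label{golden}
Let $j\ge1$, let $A$ be tame, and let $I$ be an interval of at most $\eps^{-1/2}$ sites. Then
\[
\Big\|\int_0^T\sum_{x\in I}(X_jA_x)(s)\,ds\Big\|^2\lesssim T(|I|+T).
\]
\end{prop}

We deduce it from the next identity, whose proof is in Section \ref{proofward}. Given $\bm A=\sum_{x\in I}A_x$ and deterministic weights $m$, we write $\bm A[m]=\sum_{x\in I}m(x)A_x$.

\begin{prop}\label{ward}
Let $j\ge2$, let $A$ and $B$ be tame families of mean zero, and let $I$ be an interval with $|I|\le8R$. Put $\bm A=\sum_{x\in I}A_x$ and $\bm B=\sum_{x\in I}B_x$. There are random variables $U,U',U_k$, deterministic weights $m_k$, and numbers $\gamma_k$, for $1\le k<j$, satisfying
\[
\|U\|+\|U_k\|+\max_x|m_k(x)|\le CR,\qquad\|U'\|\le CR^{1/2},\qquad|\gamma_k|\le C,
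\]
such that for $0\le s\le2T$, up to a negligible error,
\begin{equation}\label{wardidentity}
\begin{aligned}
s\langle(X_j\bm A)(s),\bm B\rangle={}&\langle U(s),\bm B\rangle+\langle\bm A(s),U'\rangle+\sum_{k=1}^{j-1}\langle(X_k\bm A)(s),U_k\rangle\\
&+\sum_{k=1}^{j-1}\Big(\big\langle(X_k\bm A[m_k])(s),\bm B\big\rangle-\big\langle(X_k\bm A)(s),\bm B[m_k]+s\gamma_k\bm B\big\rangle\Big).
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{golden}]
We may assume that $\E A_x=0$. For $j=1$ the integral is $\sum_x(A_x(T)-A_x)$, whose squared norm is at most $C|I|$. Let $j\ge2$, and assume the result for all $k<j$.

For weights $|f|\le1$ on $I$, put $\bm F=\sum_{x\in I}f(x)X_jA_x$. This has mean zero, since $X_j$ preserves $\mu$. Define
\[
\Theta(T)=\frac1T\Big\|\int_0^T\bm F(s)\,ds\Big\|^2,\qquad\Gamma(T)=\sup_{I,f}\frac{\Theta(T)}{|I|+T},
\]
where the supremum is over $|I|\le\eps^{-1/2}$. Let $\Gamma_*$ be the maximum of $1$ and the $\Gamma(T)$, over powers of two $T\in[1,\eps^{-1/3}]$. It is finite, and $\Gamma(1)\le C$. By Lemma \ref{spectral}, it suffices to prove that $\Gamma_*\lesssim1$.

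Fix a power of two $T$ with $2T\le\eps^{-1/3}$. By stationarity,
\begin{equation}\label{theta}
\Theta'(u)=\frac2{u^2}\int_0^us\langle\bm F(s),\bm F\rangle\,ds .
\end{equation}
Cut $I$ into consecutive blocks of length $R$, the last possibly shorter, and expand $\langle\bm F(s),\bm F\rangle$ over pairs of blocks. By Lemma \ref{local} and independence, pairs at distance more than $5R$ contribute negligibly. There are at most $C(|I|/R+1)$ other pairs. For each of them we apply Proposition \ref{ward}, where $\bm A$ is the sum of $f(x)A_x$ over the first block, and $\bm B$ is the sum of $f(x)X_jA_x$ over the second.

We now integrate \eqref{wardidentity} over $[0,u]$, for $u\le2T$. By the inductive hypothesis, $X_k\bm A$ and $R^{-1}X_k\bm A[m_k]$ satisfy the assumptions of Lemma \ref{spectral} with $g\lesssim T$. By the definition of $\Gamma_*$, so do $\bm B$ and $R^{-1}\bm B[m_k]$, with $g\lesssim T\Gamma_*$. Thus the terms are bounded as follows.
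\begin{enumerate}
\item The first contributes at most $\|U\|\cdot\|\int_0^u\bm B(-s)\,ds\|\lesssim T^2\Gamma_*^{1/2}$.
\item The second contributes at most $u\|\bm A\|\|U'\|\lesssim T^2$.
\item The terms with $U_k$ contribute at most $\|U_k\|\cdot\|\int_0^u(X_k\bm A)(s)\,ds\|\lesssim T^2$.
\item The last line contributes $\lesssim T^2\Gamma_*^{1/2}$, by the second bound of Lemma \ref{spectral}. For the term with the factor $s$, we first integrate by parts in $s$.
\end{enumerate}
Summing over pairs and integrating \eqref{theta} over $[T,2T]$ gives $\Theta(2T)-\Theta(T)\lesssim(|I|+T)\Gamma_*^{1/2}$. Hence $\Gamma(2T)\le\Gamma(T)+\ell^C\Gamma_*^{1/2}$. There are at most $\ell$ scales, so $\Gamma_*\lesssim\Gamma_*^{1/2}$, as required.
\end{proof}

\subsection{Properties of the Master Symmetries}

Fix $j\ge2$. On the open lattice $\Lambda=[1,n]$, let $K=\sum_k\lambda_k^j\partial_{\lambda_k}$ in the coordinates $(\lambda,w)$. In this section a \emph{local} term is a polynomial, of bounded degree and with bounded coefficients, in the entries of $L_\Lambda$ within a bounded distance of the site under consideration.

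\begin{lem}\label{master}
The following statements hold.
\begin{enumerate}
\item For smooth $G$, we have $K(G^\Lambda(s))=(KG+sX_jG)^\Lambda(s)$.
\item If $A$ is a tame family on $\Lambda$, then there is a tame family $A^\sharp$ such that
\begin{equation}\label{klocal}
KA_x=-2\sum_{k=1}^{j-1}h_{j-1-k}(x)\,X_kA_x+A_x^\sharp .
\end{equation}
\item If $G$ and its gradient grow at most polynomially in the $\sz(z_y)$, then $\E[KG]=-\E[\mathcal DG]$, where
\begin{equation}\label{divergence}
\mathcal D=jh_{j-1}(n)-\beta h_{j+1}(n)+2\theta\sum_{i+k=j-1}(L_\Lambda^k)_{nn}\,h_i(n)+(\text{a term local at }n).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{tau}, the Toda flow replaces $w_k$ with $w_ke^{-s\lambda_k}$. The chain rule then gives the first statement.

Applying $K$ multiplies the term of $\tau_x$ indexed by $\mathcal S$ by
\[
\sum_{k,l\in\mathcal S,\,k\ne l}\frac{\lambda_k^j-\lambda_l^j}{\lambda_k-\lambda_l}=\sum_{i+k=j-1}P_iP_k-jP_{j-1}.
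\]
So Lemma \ref{tau} yields
\begin{equation}\label{ktau}
K\log\tau_y=\sum_{i+k=j-1}\big(h_i(y)h_k(y)+\cu_{ik}(y)\big)-jh_{j-1}(y).
\end{equation}
The first statement implies that $KX_1=X_1K+X_j$. Applying this to $\log\tau_y$, and using \eqref{xtau} and \eqref{ktau}, gives
\begin{equation}\label{kh}
Kh_1(y)=h_j(y)-2\sum_{i+k=j-1}h_i(y)X_kh_1(y)+(\text{local}),
\end{equation}
where $X_kh_1(y)=-\cu_{1k}(y)$ is itself local, and vanishes for $k=0$.

For $y$ near $x$, write $h_i(y)=h_i(x)+(\text{local})$. We take second differences of \eqref{ktau} in $y$, using \eqref{rtau} and the fact that the second difference of $h_k$ is $X_kr_y$. We also take first differences of \eqref{kh}, using $p_y=h_1(y)-h_1(y-1)$. This gives \eqref{klocal} with $A_x$ replaced by $r_y$ or $p_y$, with a local remainder. The chain rule gives the general case.

In particular, the coefficients of $K$ in the coordinates $(p,r)$ are polynomials in the entries of $L_\Lambda$, so we may integrate by parts. By \eqref{jacobian}, the divergence of $K$ for Lebesgue measure is $j\sum_k\lambda_k^{j-1}=jh_{j-1}(n)$. The logarithm of the density of $\mu$ on $\Lambda$ is, up to a constant,
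\[
-\frac\beta2\sum_k\lambda_k^2-\theta\sum_{x<n}r_x=-\frac\beta2\sum_k\lambda_k^2+\theta(\log\tau_n-\log\tau_{n-1}-\log\tau_1).
\]
Applying $K$ to this, with \eqref{ktau} and $K\tau_1=0$, gives \eqref{divergence}.
\end{proof}

\subsection{Proof of Proposition \ref{ward}}\label{proofward}

\begin{proof}
Let $I'$ and $\Lambda$ consist of the sites within distance $5R$ and $10R$ of $I$, respectively. Label $\Lambda$ as $[1,n]$, and let $x_0$ be the site immediately to the left of $I'$. We write $\approx$ for equality up to a negligible error. By Lemma \ref{master} and the polynomial bounds,
\begin{equation}\label{ibp}
s\E\big[(X_j\bm A)^\Lambda(s)\bm B\big]=-\E\big[(K\bm A)^\Lambda(s)\bm B\big]-\E\big[\bm A^\Lambda(s)K\bm B\big]-\E\big[\mathcal D\bm A^\Lambda(s)\bm B\big].
\end{equation}

We use Lemma \ref{local} in two ways. First, for a tame function at a site of $I'$, the open evolution may be replaced by the periodic one. Second, an evolved tame function at $y\in\Lambda$ may be replaced by a function of the initial data within distance $2R$ of $y$. So expectations of products factor, up to negligible errors, when the relevant neighborhoods are disjoint.

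\emph{The term with $\mathcal D$.} Let $\bm D$ be the sum over $y\in I'$ of
\[
j(L^{j-1})_{yy}-\beta(L^{j+1})_{yy}+2\theta\sum_{i+k=j-1}\E\big[(L_\Lambda^k)_{nn}\big](L^i)_{yy},
\]
minus its mean. Each $h_i(n)$ in \eqref{divergence} is conserved by the open flow, so we may evaluate it at time $s$. We then split it into its sums over $I'$ and over $\Lambda\setminus I'$. This gives $\mathcal D=\bm D^\Lambda(s)+\mathcal D_1+\mathcal D_2$, where
\[
\mathcal D_1=2\theta\sum_{i+k=j-1}\big((L_\Lambda^k)_{nn}-\E(L_\Lambda^k)_{nn}\big)\sum_{y\in I'}\big((L^i)_{yy}\big)^\Lambda(s),
\]
and $\mathcal D_2$ involves only constants and evolved tame functions at sites outside $I'$.

In each term of $\mathcal D_1$, the first factor is centered and depends only on sites near $n$. Hence $\E\mathcal D_1\approx0$ and $\E[\mathcal D_1\bm A^\Lambda(s)\bm B]\approx0$. We have $\E\mathcal D=0$ by Lemma \ref{master} with $G=1$, and $\E\bm D^\Lambda(s)\approx0$ by stationarity. So $\E\mathcal D_2\approx0$, and factorization gives $\E[\mathcal D_2\bm A^\Lambda(s)\bm B]\approx0$. Therefore
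\begin{equation}\label{term1}
\E\big[\mathcal D\bm A^\Lambda(s)\bm B\big]\approx\langle(\bm D\bm A)(s),\bm B\rangle .
\end{equation}

\emph{The terms with $K$.} For $x\in I$, write
\[
2h_{j-1-k}(x)=m_k(x)+\mathfrak b_k+\xi_k(x).
\]
Here $m_k(x)$ is the mean, $\mathfrak b_k$ is the centered contribution of the sites $y\le x_0$, and $\xi_k(x)$ is the centered contribution of the sites $x_0<y\le x$. Put $\gamma_k=2\E\cu_{j-1-k,1}(x_0)$. By \eqref{xtau} and stationarity, $\E\mathfrak b_k^\Lambda(s)\approx-s\gamma_k$. By factorization, $\mathfrak b_k^\Lambda(s)$ and $\mathfrak b_k$ may be replaced by their means in \eqref{ibp}. So \eqref{klocal} gives
\begin{align}
-\E\big[(K\bm A)^\Lambda(s)\bm B\big]&\approx\sum_{k,x}\big\langle\big((m_k(x)-s\gamma_k+\xi_k(x))X_kA_x\big)(s),\bm B\big\rangle-\langle\bm A^\sharp(s),\bm B\rangle,\label{term2}\\
-\E\big[\bm A^\Lambda(s)K\bm B\big]&\approx\sum_{k,x}\big\langle\bm A(s),(m_k(x)+\xi_k(x))X_kB_x\big\rangle-\langle\bm A(s),\bm B^\sharp\rangle,\label{term3}
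\end{align}
where $\bm A^\sharp$ and $\bm B^\sharp$ are the sums over $I$ of $A_x^\sharp$ and $B_x^\sharp$.

The flow of $X_k$ preserves $\mu$ and commutes with the Toda flow, so $\langle\bm A(s),X_kG\rangle=-\langle(X_k\bm A)(s),G\rangle$. We apply this in \eqref{term3}, with $G=(m_k(x)+\xi_k(x))B_x$. Inserting \eqref{term1}, \eqref{term2}, and \eqref{term3} into \eqref{ibp} then gives \eqref{wardidentity}, with
\[
U=\sum_{k,x}\xi_k(x)X_kA_x-\bm A^\sharp-\bm D\bm A,\qquad U_k=-\sum_x\xi_k(x)B_x,\qquad U'=-\bm B^\sharp-\sum_{k,x}\big(X_k\xi_k(x)\big)B_x .
\]
Since $\E\bm A=0$, we may subtract from $U'$ its mean.

\emph{The norm bounds.} We have $|m_k(x)|\le CR$ and $\|\bm A^\sharp\|\le CR$. The other terms of $U$ and $U_k$ are double sums of products of two centered tame functions. In their second moments, a term vanishes unless each of its four sites lies within a bounded distance of another. This leaves $O(R^2)$ terms, so $\|U\|+\|U_k\|\le CR$.

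Finally, $X_k\xi_k(x)=2\cu_{j-1-k,k}(x_0)-2\cu_{j-1-k,k}(x)$ by \eqref{xtau}. So $U'$ is the sum of a tame family over $I$, plus a local function at $x_0$ times $\bm B$. Its variance is thus at most $CR$.
\end{proof}

\section{Analysis of the Perturbed Dynamics}

Assumption \ref{assume} is in force in this section. Let $\mathcal L^\eps=X_1+\eps X_{\bm W}$ be the generator of the perturbed flow.

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{consequences}}\label{proofmain}

The following lemma is proven in Section \ref{proofcorrector}.

\begin{lem}\label{corrector}
Let $A$ be tame, let $I$ be an interval with $|I|\le R$, and put $\bm F_I=\sum_{x\in I}X_jA_x$. There is a smooth function $\chi_I$ of the sites within distance $3R$ of $I$, obeying the polynomial bounds, such that for every $\delta>0$,
\[
\|\chi_I\|_\eps\le C\eps^{-\delta}(RT)^{1/2},\qquad\|\mathcal L^\eps\chi_I+\bm F_I\|_\eps\le C\eps^{-\delta}R^{1/2}\big(T^{-1/2}+\eps T^{5/2}\big).
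\]
\end{lem}

\begin{prop}\label{perturbed}
Let $A$ be tame and put $\bm F=\sum_{x=1}^NX_jA_x$. For all $\delta>0$ and $t\ge0$,
\[
\Var_\eps\Big(\int_0^t\bm F^\eps(s)\,ds\Big)^{1/2}\le CN^{1/2}\eps^{-\delta}\big(t^{1/2}+\eps^{1/6}t\big).
\]
\end{prop}

\begin{proof}
For $t\le1$, this follows from stationarity and $\Var_\eps\bm F\le CN$. Otherwise take $T=\min\{t,\eps^{-1/3}\}$, so that $\eps T^{5/2}\le T^{-1/2}$. Cut the ring into blocks $I$ of length $R$, one possibly shorter. Put $\chi=\sum_I\chi_I$ and $\mathcal E=\sum_I(\mathcal L^\eps\chi_I+\bm F_I)$. Then
\[
\int_0^t\bm F^\eps(s)\,ds=\chi-\chi^\eps(t)+\int_0^t\mathcal E^\eps(s)\,ds .
\]
In both sums over $I$, each term is independent under $\mu^\eps$ of all but a bounded number of the others. So Lemma \ref{corrector} gives $\Var_\eps\chi\le C\eps^{-2\delta}NT$ and $\Var_\eps\mathcal E\le C\eps^{-2\delta}N/T$. By stationarity, the standard deviation in question is at most $CN^{1/2}\eps^{-\delta}(T^{1/2}+tT^{-1/2})$, which implies the claim.
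\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We have $\mathcal L^\eps H_j=-\eps X_j\bm W$, and $H_j^\eps(t)-H_j$ has mean zero. So the theorem is the case $A=W$ of Proposition \ref{perturbed}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
Theorem \ref{main}, applied with $\delta/2$, gives
\begin{equation}\label{small}
\|H_j^\eps(t)-H_j\|_\eps^2\le CN\eps^\delta,\qquad\text{for }t\le\eps^{-7/6+\delta}.
\end{equation}
Since $\widehat H_j$ and $H_j$ have the same increments, the first statement follows once we show that $\|\widehat H_j\|_\eps^2\ge cN$. Consider the orthogonal (Hoeffding) decomposition of $H_j$ for the product measure $\mu^\eps$. Its components on the pairs $\{x,x+1\}$ are orthogonal to each other and to all sums of one-site functions, in particular to the four conserved quantities. The polynomial $\E_\eps[H_j\mid z_x,z_{x+1}]$ contains the monomial $a_x^2p_{x+1}^{j-1}$ with coefficient $1$, so these components are nonzero. Their norms are bounded below uniformly for small $\eps$, by continuity of moments. This proves the first statement.

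The random variable in the second statement is the time integral of
\[
\eps\sum_{x,y}f_xX_{W_y}q_j(x)=-\eps\sum_yf_yX_jW_y+\eps\sum_{x,y}(f_x-f_y)X_{W_y}q_j(x).
\]
Proposition \ref{perturbed} bounds the first term on the right. The second is $\eps/N$ times the sum of a tame family, so its time integral has variance at most $CN(\eps t/N)^2\le CN\eps^\delta$.

For the third statement, note that $H_2=\sum_x(p_x^3/3+(p_x+p_{x+1})a_x^2)$ and $\mathcal J$ are centered, with norms at most $CN^{1/2}$. Integration by parts in $r_x$ gives $\E_\eps[\mathcal JH_2]=\beta^{-2}\sum_x\E_\eps a_x^2\ge cN$. By \eqref{small} and stationarity, $\E_\eps[\mathcal J^\eps(s)H_2]\ge cN/2$ for $s\le t$. We conclude by integrating in $s$ and applying the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Lemma \ref{corrector}}\label{proofcorrector}

\begin{proof}
Let $\Lambda=[1,n]$ consist of the sites within distance $3R$ of $I$, and define
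\[
\chi=\chi_I=\int_0^T\Big(1-\frac sT\Big)\bm F_I^\Lambda(s)\,ds=\frac1T\int_0^T\int_0^u\bm F_I^\Lambda(s)\,ds\,du .
\]
On functions of the variables of $\Lambda$, the periodic and open Toda generators differ only at $p_1$ and $p_n$. Hence
\begin{equation}\label{remainder}
\mathcal L^\eps\chi+\bm F_I=\frac1T\int_0^T\bm F_I^\Lambda(s)\,ds+\big(a_0^2\partial_{p_1}\chi-a_n^2\partial_{p_n}\chi\big)+\eps X_{\bm W}\chi .
\end{equation}

\emph{Change of measure.} Let $\mathsf G_0$ be the event that $\sz(z_y)\le\ell^2$ for $0\le y\le n+1$. Let $\mathsf G\subseteq\mathsf G_0$ be the event that, in addition, $\sz(z_y^\Lambda(s))\le2\ell^2$ for all $s\in[0,T]$ and all $y$ within distance $R$ of $I$. By Lemmas \ref{cone} and \ref{local}, $\mathsf G$ is overwhelmingly probable under $\mu$.

On the sites $[0,n+1]$, the density of $\mu^\eps$ with respect to $\mu$ is $\prod_ye^{-\beta\eps W_y}/\E e^{-\beta\eps W_y}$. By the lower bound on $W_y$ and Jensen's inequality, it is at most $e^{C\eps n\ell^2}\le2$ on $\mathsf G_0$. Under $\mu^\eps$, each $\sz(z_y)$ has a uniformly bounded exponential moment. It follows that the complement of $\mathsf G$ has negligible probability under $\mu^\eps$ as well. By the polynomial bounds, it thus suffices to estimate $\chi$ and \eqref{remainder} in $L^2(\mu)$, on the event $\mathsf G$.

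\emph{The Toda terms.} Proposition \ref{golden} and Lemma \ref{local} give $\|\chi\|\lesssim(RT)^{1/2}$. They also show that the first term on the right side of \eqref{remainder} has norm $\lesssim(R/T)^{1/2}$.

On $\mathsf G$, increasing $p_1$ by $\sigma\in[0,1]$ changes $\chi$ by at most $e^{-\ell^2/2}$, by Lemma \ref{cone} applied on $[2,n-1]$. Along this segment $|\partial_{p_1}^2\chi|\le\eps^{-C}$. Taking $\sigma=e^{-\ell^2/4}$ in Taylor's formula shows that $\partial_{p_1}\chi$ is negligible on $\mathsf G$. The same holds for $\partial_{p_n}\chi$.

\emph{The perturbation.} Fix $\delta>0$. It remains to prove that
\begin{equation}\label{interpolation}
\|\bm 1_{\mathsf G}X_{\bm W}\chi\|\le C\eps^{-\delta}RT\|\chi\|+1,
\end{equation}
since the right side is $\lesssim\eps^{-\delta}R^{1/2}T^{5/2}$ and $\delta$ is arbitrary.

Let $\phi:\mathbb{R}^2\to[0,1]$ be smooth with $|\nabla\phi|\le C$, equal to $1$ on $\{\sz\le\ell^2\}$, and supported within distance $1$ of that set. Let $Y$ be the vector field whose component at $y\in\Lambda$ is that of $X_{\bm W}$ times $\phi(z_{y-1})\phi(z_y)\phi(z_{y+1})$, and whose other components vanish. The components of $Y$ and their gradients are $\lesssim1$, and $Y$ moves only sites with $\sz(z_y)\le C\ell^2$.

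Put $\sigma_0=\eps^\delta(RT)^{-1}$, and let $\Psi_\sigma(z)=z+\sigma Y(z)$ for $0\le\sigma\le\sigma_0$. This map is a diffeomorphism. Its Jacobian, and the factor by which it changes the density of $\mu$, are both $\exp(O(\sigma_0n\ell^C))=1+o(1)$. Hence $\psi(\sigma)=\chi\circ\Psi_\sigma$ satisfies
\begin{equation}\label{quasi}
\|\psi(\sigma)\|\le2\|\chi\|,\qquad\text{for }0\le\sigma\le\sigma_0 .
\end{equation}

On $\mathsf G$ we have $\psi'(0)=X_{\bm W}\chi$. There, Lemma \ref{analytic} shows that the open flow started from $z+\sigma Y(z)$ is holomorphic in $\sigma$ on a disc of radius $\ell^{-C}(RT)^{-1}\ge2\sigma_0$. On that disc its coordinates change by $\lesssim1$. For real $\sigma$, the same lemma keeps $\sz\lesssim1$ at the sites near $I$. Cauchy's estimates and the chain rule therefore give, for each fixed $k$,
\[
\sup_{0\le\sigma\le\sigma_0}|\psi^{(k)}(\sigma)|\le\ell^{C_k}(RT)^{k+1}\qquad\text{on }\mathsf G .
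\]
By Taylor's formula and polynomial interpolation,
\[
|\psi'(0)|\le\frac{C_k}{\sigma_0}\sum_{i=0}^{k-1}\Big|\psi\Big(\frac{i\sigma_0}k\Big)\Big|+C_k\sigma_0^{k-1}\sup_{0\le\sigma\le\sigma_0}|\psi^{(k)}(\sigma)| .
\]
On $\mathsf G$, the last term is at most $C_k\ell^{C_k}\eps^{\delta(k-1)}(RT)^2$. This is less than $1$ if $k$ is large in terms of $\delta$ and $\eps$ is small. Together with \eqref{quasi}, this proves \eqref{interpolation}.
\end{proof}

\section{The FPUT Chain at Low Temperature}\label{fputsection}

We now prove Theorem \ref{fput}. Constants in this section do not depend on $\beta$ or $N$, and $\|\cdot\|$ is the norm of $L^2(\nu_\beta)$.

\subsection{The Generator in an Orthonormal Basis}

Put $g=\beta^{-1/2}$, and define $u_m$ for $m\in\mathbb{Z}/2N\mathbb{Z}$ by $p_x=gu_{2x}$ and $r_x=gu_{2x+1}$. The $u_m$ are independent. They are standard Gaussians for even $m$. For odd $m$, their density is proportional to
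\[
\exp\big(-u^2/2+gu^3/6-g^2bu^4/24\big)\le e^{-cu^2},
\]
where we used $b>1/3$. The generator of $\Phi_t$ is
\begin{equation}\label{generator}
\mathcal L=\sum_m(u_{m+1}-u_{m-1})\partial_m+\sum_{m\text{ odd}}\Big(-\frac g2u_m^2+\frac{g^2b}6u_m^3\Big)(\partial_{m-1}-\partial_{m+1}).
\end{equation}

Products of one-site orthonormal polynomials form an orthonormal basis of $L^2(\nu_\beta)$. We identify this basis with the Hermite basis obtained at $g=0$, and thereby identify $L^2(\nu_\beta)$ with Fock space. Let $\an_m$ and $\an_m^*$ be the annihilation and creation operators. Let $\mathcal F_d$ be the space of polynomials of degree at most $d$, so that $\mathcal L\mathcal F_d\subseteq\mathcal F_{d+2}$. Define
\[
\mathcal L_0=\sum_m(\an_{m+1}^*-\an_{m-1}^*)\an_m,\qquad\mathcal V=-\frac12\sum_{m\text{ odd}}(\an_m^*)^2(\an_{m-1}-\an_{m+1}).
\]
The operator $\mathcal L_0$ is skew-symmetric and preserves degree. It is diagonal in the Fourier modes $\hat\an_\kappa$, for $\kappa\in(\pi/N)\mathbb{Z}/2\pi\mathbb{Z}$, with frequencies $2\sin\kappa$.

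\begin{lem}\label{expansion}
For fixed $d$, we have $\mathcal L=\mathcal L_0+g(\mathcal V-\mathcal V^*)+O(g^2)$ in operator norm on $\mathcal F_d$. Both $\mathcal V$ and $\mathcal V^*$ are bounded there.
\end{lem}

\begin{proof}
By \eqref{generator}, $\mathcal L$ maps a basis element of $\mathcal F_d$ to a combination of boundedly many basis elements. Since $\nu_\beta$ is invariant, the matrix of $\mathcal L$ is skew-symmetric, so its rows are sparse as well. Its entries are bounded sums of products of one-site matrix elements, each of which has an expansion to first order in $g$ with error $O(g^2)$. By the Schur test, the entrywise expansion holds in operator norm. The term of order zero is $\mathcal L_0$.

The model is invariant under $(u,g)\mapsto(-u,-g)$, so the first order term changes the degree by an odd amount. That amount is $\pm1$, because $\mathcal L$ is skew-symmetric and raises the degree by at most two. The first sum in \eqref{generator} does not raise the degree. So the raising part of the first order term is that of $-\frac12\sum_{m\text{ odd}}u_m^2(\partial_{m-1}-\partial_{m+1})$ at $g=0$, which is $\mathcal V$. By skew-symmetry, the lowering part is $-\mathcal V^*$.
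\end{proof}

\subsection{Resonance Estimates}

Put $\mathcal U(s)=e^{s\mathcal L_0}(\mathcal L-\mathcal L_0)e^{-s\mathcal L_0}$. On $\mathcal F_d$, its norm is at most $C_dg$.

\begin{lem}\label{three}
If $J$ is a time interval with $|J|\le S$ and $1\le S\le\beta$, then $\int_J\mathcal U(s)\,ds$ has norm at most $C_dgS^{1/2}$ on $\mathcal F_d$.
\end{lem}

\begin{proof}
The error in Lemma \ref{expansion} contributes $O(g^2S)=O(gS^{1/2})$. By taking adjoints, it suffices to bound $\int_Je^{s\mathcal L_0}\mathcal Ve^{-s\mathcal L_0}ds$ by $C_dS^{1/2}$. This operator equals $\sum\mathcal K(\kappa_1,\kappa_2;\kappa)\hat\an_{\kappa_1}^*\hat\an_{\kappa_2}^*\hat\an_\kappa$, summed over $\kappa_1+\kappa_2\equiv\kappa$ modulo $\pi$, where
\[
|\mathcal K|\le CN^{-1/2}|\sin\kappa|\min\{S,|\Omega|^{-1}\},\qquad\Omega=\sin\kappa_1+\sin\kappa_2-\sin\kappa .
\]
Its norm on $\mathcal F_d$ is at most $C_d$ times the norm of $\mathcal K$ as a map from the one-particle to the two-particle space. Each pair $(\kappa_1,\kappa_2)$ occurs with only two values of $\kappa$. So it suffices to show that $\sum_{\kappa_1,\kappa_2}|\mathcal K|^2\le CS$ for every $\kappa$.

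Fix $\sigma\in\{0,1\}$ and consider the terms with $\kappa_1+\kappa_2\equiv\kappa+\sigma\pi$ modulo $2\pi$. Write $2\eta=\kappa+\sigma\pi$, $\kappa_1=\eta+y$, $\kappa_2=\eta-y$, and $y_0=\eta+\sigma\pi$. Then $|\sin\kappa|\le2|\sin\eta|$, and
\[
|\Omega|=2|\sin\eta|\,|\cos y-\cos y_0|=4|\sin\eta|\,\Big|\sin\frac{y-y_0}2\Big|\,\Big|\sin\frac{y+y_0}2\Big| .
\]
The larger of the last two factors is at least $|\sin y_0|/2=|\sin\eta|/2$. Hence $|\Omega|\ge c\sin^2\eta\cdot\dist(y,\pm y_0+2\pi\mathbb{Z})$. We may assume $\sin\eta\ne0$. Since $y$ ranges over a grid of spacing $\pi/N$, the sum of $|\mathcal K|^2$ is at most $C\sin^2\eta\,(S/\sin^2\eta+S^2/N)\le CS$.
\end{proof}

\begin{lem}\label{four}
We have $\beta\mathcal LH_j=g^2F+F'$, where $\|F'\|\le Cg^3N^{1/2}$, and $F\in\mathcal F_4$ has $\|F\|\le CN^{1/2}$. If $|J|\le S$ and $1\le S\le\beta$, then $\|\int_Je^{s\mathcal L_0}F\,ds\|\le C(NS)^{1/2}$.
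\end{lem}

\begin{proof}
Let $W(r)=V(r)-(e^{-r}-1+r)=(b-1)r^4/24+O(r^5)$. Since $\sum_xr_x$ generates no flow, $\mathcal LH_j=-\sum_xW'(r_x)X_jr_x$. By reflection symmetry, the linearization of $(L^j)_{xx}$ at the origin is symmetric under $u_{2x+i}\leftrightarrow u_{2x-i}$. By \eqref{xj}, the linearization of $X_jr_x$ is then $g(\mathcal Cu)_{2x+1}$, where $\mathcal C$ is a convolution with an antisymmetric kernel of finite range. The symbol of $\mathcal C$ is $\mathrm{i}\omega(\kappa)$, for an odd trigonometric polynomial $\omega$. Thus
\[
\beta\mathcal LH_j=-\frac{g^2(b-1)}6\sum_{m\text{ odd}}u_m^3(\mathcal Cu)_m+O(g^3),
\]
where the error is a sum of $N$ local functions, each of norm $O(g^3)$. Replacing each summand by the vector with the coefficients it has at $g=0$ produces an error of the same type. We therefore take
\[
F=-\frac{b-1}6(F_4+3F_2),\qquad F_4=\sum_{m\text{ odd}}(\an_m^*)^3(\mathcal C\an^*)_m1,\qquad F_2=\sum_{m\text{ odd}}\an_m^*(\mathcal C\an^*)_m1 .
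\]
Both $\mathcal LH_j$ and $F$ have mean zero, so $F'$ does too. The bounds on $\|F\|$ and $\|F'\|$ then follow from the independence of distant sites.

In Fourier variables, $F_k$ is supported on $\kappa_1+\cdots+\kappa_k\in\pi\mathbb{Z}$, and its symmetrized coefficients are bounded by $CN^{1-k/2}|\sum_i\omega(\kappa_i)|$. With $\Omega=\sum_i\sin\kappa_i$, we obtain
\begin{equation}\label{foursum}
\Big\|\int_Je^{s\mathcal L_0}F_k\,ds\Big\|^2\le CN^{2-k}\sum_{\kappa_1+\cdots+\kappa_k\in\pi\mathbb{Z}}\Big|\sum_i\omega(\kappa_i)\Big|^2\min\{S^2,\Omega^{-2}\}.
\end{equation}
Terms with $|\sum_i\omega(\kappa_i)|\le C|\Omega|$ contribute at most $CN$. This covers all terms for $k=2$, where $\kappa_2$ is $-\kappa_1$ or $\pi-\kappa_1$. It also covers the terms for $k=4$ with $\sum_i\kappa_i\equiv0$ modulo $2\pi$. Indeed, there we have for every integer $l$ that
\[
\sum_{i=1}^4\sin(l\kappa_i)=4\sin\frac{l(\kappa_1+\kappa_2)}2\,\sin\frac{l(\kappa_1+\kappa_3)}2\,\sin\frac{l(\kappa_2+\kappa_3)}2,
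\]
and $|\sin l\alpha|\le|l||\sin\alpha|$.

It remains to treat the torus on which $\sum_{i=1}^4\kappa_i\equiv\pi$. At a critical point of $\Omega$ on this torus, all the $\cos\kappa_i$ are equal, so $\kappa_i=\pm\kappa_0$ for some $\kappa_0$. If also $\Omega=0$, then either $\sin\kappa_0=0$ or each sign occurs twice. In both cases $\sum_i\kappa_i\equiv0$, a contradiction. So $0$ is a regular value of $\Omega$, and the proportion of grid points with $|\Omega|\le\eta$ is at most $C(\eta+N^{-1})$. These terms therefore contribute at most $CN(S+S^2/N)\le CNS$ to \eqref{foursum}.
\end{proof}

\subsection{Proof of Theorem \ref{fput}}

Put $F(s)=e^{s\mathcal L_0}F$. For a time interval $J$, define the iterated integrals
\[
Y_k(J)=\int_{s_1<\cdots<s_k}\mathcal U(s_1)\cdots\mathcal U(s_k),\qquad Z_k(J)=\int_{s_1<\cdots<s_k<s}\mathcal U(s_1)\cdots\mathcal U(s_k)F(s),
\]
where all variables range over $J$, and $Y_0$ is the identity.

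\begin{lem}\label{iterated}
Fix $k$ and $d$. If $|J|\le S$ and $1\le S\le\beta$, then
\[
\|Y_k(J)\|_{\mathcal F_d}\le C(gS^{1/2})^k(\log 3S)^C,\qquad\|Z_k(J)\|\le C(NS)^{1/2}(gS^{1/2})^k(\log 3S)^C .
\]
\end{lem}

\begin{proof}
The bounds for $Y_1$ and $Z_0$ are Lemmas \ref{three} and \ref{four}. We induct on $k$, for all $d$ simultaneously. If $J_1$ and $J_2$ are the left and right halves of $J$, then
\[
Y_k(J)=\sum_{i=0}^kY_i(J_1)Y_{k-i}(J_2),\qquad Z_k(J)=Z_k(J_1)+\sum_{i=0}^kY_i(J_1)Z_{k-i}(J_2).
\]
Let $y(S)$ be the supremum of $(gS^{1/2})^{-k}\|Y_k(J)\|_{\mathcal F_d}$ over $|J|\le S$. Then $y(S)\le C$ for $S\le2$. The first identity and the inductive hypothesis give
\[
y(2S)\le2^{1-k/2}y(S)+C(\log3S)^C .
\]
For $k\ge2$ the factor $2^{1-k/2}$ is at most $1$, so $y(S)\le C(\log3S)^{C+1}$. The same argument applies to $Z_k$, where the factor is $2^{1-(k+1)/2}$, which is at most $1$ for $k\ge1$.
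\end{proof}

\begin{proof}[Proof of Theorem \ref{fput}]
We may assume that $\delta<1$. The unitary operators $E(s)\psi=(e^{-s\mathcal L_0}\psi)\circ\Phi_s$ satisfy $E'(s)=E(s)\mathcal U(s)$ on polynomials, and $F\circ\Phi_s=E(s)F(s)$. Iterating the integrated equation $n$ times gives
\[
\int_0^SF\circ\Phi_s\,ds=\sum_{k=0}^{n-1}Z_k([0,S])+\int_0^SE(s)\,\mathcal U(s)Z_{n-1}([s,S])\,ds .
\]
Let $1\le S\le\beta^{1-\delta}$, so that $gS^{1/2}\le\beta^{-\delta/2}$. Choose $n$ with $(n-1)\delta\ge1$, so that $gS(gS^{1/2})^{n-1}\le1$. By Lemma \ref{iterated}, the right side then has norm at most $C(NS)^{1/2}(\log\beta)^C$. Since $g^3S\le g^2S^{1/2}$, Lemma \ref{four} yields
\[
\beta\|H_j\circ\Phi_S-H_j\|\le C\beta^{-1}(NS)^{1/2}(\log\beta)^C .
\]
For $S\le1$, the same bound follows from $\|\beta\mathcal LH_j\|\le Cg^2N^{1/2}$. This proves the theorem for $t\le\beta^{1-\delta}$. For larger $t$, split $[0,t]$ into at most $2t\beta^{\delta-1}$ intervals of length at most $\beta^{1-\delta}$. Stationarity and the triangle inequality then give the bound $CN^{1/2}\beta^{-3/2+\delta/2}t(\log\beta)^C$.
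\end{proof}

\begin{rem}\label{fputvariance}
As $\beta\to\infty$, the Hoeffding component of $\beta H_j$ on the sites $\{x,x+1\}$ converges to the bilinear form given by the mixed second derivatives of $H_j$ at the origin. This form is nonzero for $j\ge2$. Indeed, at the origin $\partial_{p_x}(L^j)_{x+1,x+1}>0$ for odd $j\ge3$, and $\partial_{a_x}(L^j)_{x+1,x+1}>0$ for even $j$. As in the proof of Corollary \ref{consequences}, $\beta H_j$ is then at distance at least $cN^{1/2}$ from all sums of one-site functions.
\end{rem}

\appendix

\section{Proofs of Results From Section \ref{prelim}}\label{appendix}

\begin{proof}[Proof of Lemma \ref{tau}]
Normalize $\sum_kw_k=1$, and let $v_k$ be the unit eigenvectors. Then $v_k(y)$ is $w_k^{1/2}$ times a polynomial of degree $y-1$ evaluated at $\lambda_k$. Hence the probability of $\mathcal S$ is $\det[v_k(y)]_{k\in\mathcal S,\,y\le x}^2$. So $\mathcal S$ is a determinantal process with projection kernel $\sum_{y\le x}v_k(y)v_l(y)$. The usual formulas for the mean and covariance of its linear statistics give $h_i(x)$ and $\cu_{ik}(x)$.

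It follows that the vector field $-\sum_k\lambda_k^iw_k\partial_{w_k}$ satisfies \eqref{xtau}. By \eqref{rtau} and $p_x=h_1(x)-h_1(x-1)$, it then satisfies \eqref{xj}, and so equals $X_i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{analytic}]
Let $\mathcal M_x(s;z)$ be the minor of $e^{-sL_\Lambda}$ on the rows and columns $[1,x]$. By the Cauchy--Binet formula, it is the ratio of the values of $\tau_x$ at times $s$ and $0$. So \eqref{rtau} and \eqref{xtau} give
\begin{equation}\label{minors}
r_x^\Lambda(s)=r_x-\log\frac{\mathcal M_{x+1}\mathcal M_{x-1}}{\mathcal M_x^2},\qquad\sum_{y\le x}p_y^\Lambda(s)=-\partial_s\log\mathcal M_x,\qquad a_x^\Lambda(s)^2=\partial_s^2\log\mathcal M_x .
\end{equation}

We now use the argument of Karlin--McGregor \cite{KM}. Conjugating $-L_\Lambda$ by the diagonal matrix with entries $(-1)^y$ makes its off-diagonal entries positive, and does not change $\mathcal M_x$. On the $x$-th exterior power, the conjugated matrix has diagonal entries $-\sum_{y\in\mathcal S}p_y$. It also moves one particle across a bond $(y,y+1)$ to an empty site, with weight $a_y>0$. Expanding the exponential in these moves writes $\mathcal M_x(s;z)$ as the total mass of a positive measure on families of $x$ non-intersecting paths. Let $\mathbf E$ be the expectation for the normalized measure.

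Let $o_y$ be the time for which $y$ is occupied, let $n_y$ be the number of jumps across $(y,y+1)$, and put $Z=\sum_y(o_y+n_y)$. For a complex perturbation $\zeta=(\zeta^p,\zeta^r)$,
\[
\frac{\mathcal M_x(s;z+\zeta)}{\mathcal M_x(s;z)}=\mathbf E\exp\Big(-\sum_y\zeta_y^po_y-\frac12\sum_y\zeta_y^rn_y\Big).
\]
A principal minor of size $x$ of $e^{-sL_\Lambda}$ lies between $e^{-xs\|L_\Lambda\|}$ and $e^{xs\|L_\Lambda\|}$. Taking $\zeta^p=-1$ and $\zeta^r=-2$ therefore shows that $\mathbf Ee^Z\le e^{CnTM}$. If all entries of $\zeta$ have modulus at most $\rho=c(nTM)^{-1}$, then Jensen's inequality gives
\[
\Big|\frac{\mathcal M_x(s;z+\zeta)}{\mathcal M_x(s;z)}-1\Big|\le\mathbf Ee^{\rho Z}-1\le(\mathbf Ee^Z)^\rho-1\le\frac12 .
\]

So the logarithm $\varphi(s)$ of this ratio is holomorphic in $\zeta$, and $|\varphi|\le1$. The first two formulas in \eqref{minors} define the holomorphic extension, and the first shows that $r_x^\Lambda(s)$ changes by at most $C$. The third formula persists by analytic continuation, so $|\varphi''|\le CM^2$. Interpolating between $\varphi$ and $\varphi''$ on unit intervals gives $|\varphi'|\le CM^2$, which bounds the change of $p_x^\Lambda(s)$.
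\end{proof}

\begin{proof}[Proof of Lemma \ref{cone}]
The equations of motion are $\dot p_y=a_{y-1}^2-a_y^2$ and $\dot a_y=a_y(p_y-p_{y+1})/2$. Let $d_k(s)$ be the largest difference between the variables $p_y,a_y$ of the two trajectories, over sites of $\Lambda$ at distance at least $k$ from the non-free endpoints. Then $d_1\le8\ell$ and $d_{k+1}(s)\le C\ell\int_0^sd_k$. Since $R\ge T\ell^2$, iterating gives
\[
d_{R-1}\le8\ell\,\frac{(2C\ell T)^{R-2}}{(R-2)!}\le e^{-2\ell^2}.
\]
Integrating $\dot r_y=p_{y+1}-p_y$ gives the bound for $r_y$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
For small $c>0$, stationarity gives
\[
\E\sup_{0\le s\le2T}e^{c\sz(z_y(s))}\le\E e^{c\sz(z_y)}+2T\,\E\big|X_1e^{c\sz(z_y)}\big|\le CT .
\]
Markov's inequality and a union bound prove the first statement.

On the event of the first statement, for the relevant interval, the periodic trajectory has $|p_y|,a_y\le\ell$. The open trajectories have $|p_y|,a_y\le3\ell$, since the norms of their Lax matrices are conserved. So Lemma \ref{cone} bounds both differences in the second statement by $\eps^{-C}e^{-\ell^2}$. Off this event we use H\"older's inequality, together with stationarity for the periodic flow and the polynomial bounds for the open ones.
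\end{proof}

\begin{proof}[Proof of Lemma \ref{spectral}]
Let $\varrho_i$ be the spectral measure of $G_i$ for the Toda flow. Then
\[
\Big\|\int_0^SG_i(s)\,ds\Big\|^2=\int\frac{4\sin^2(S\omega/2)}{\omega^2}\,\varrho_i(d\omega).
\]
So $\varrho_i([-\eta,\eta])\le Cg_i\eta$ for all $\eta\ge1/T$, and $\varrho_i(\mathbb{R})\le g_i$. The mixed spectral measure has total variation at most $(\varrho_1(E)\varrho_2(E))^{1/2}$ on any set $E$. Finally, $|\int_0^ue^{\mathrm{i}\omega s}ds|\le2\min\{T,|\omega|^{-1}\}$. Both bounds follow by summing over the ranges $|\omega|\le1/T$ and $|\omega|>1$, and the dyadic ranges between them.
\end{proof}

\end{document}
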